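\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}

\theoremstyle{definition} \newtheorem{defi}{Definition}[subsection]
\theoremstyle{plain} \newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lm}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\theoremstyle{definition} \newtheorem{ex}[defi]{Example}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

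\title{Failure of the reciprocity between tilting modules and simple modules in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the reciprocity between tilting modules and simple modules, or equivalently Donkin's tilting conjecture, for $SL_n$ in characteristic $p$. We show that it fails for all $n\geq p$ whenever $p$ is sufficiently large, and also whenever $p\geq 13$ and $p+2$ is composite. Thus the conjecture is false in type $A$, and false when $p$ equals the Coxeter number.

To prove this, we show that Donkin's tensor product formula forces a congruence between two intersection forms on an affine flag variety, and we compute an example violating it.
\end{abstract}

\section{Introduction}

Let $G$ be a semisimple, simply connected algebraic group in characteristic $p>0$, with Coxeter number $h$. For a restricted weight $\lambda$, the tilting module $T((p-1)\rho+\lambda)$ is injective over the Frobenius kernel $G_1$. Donkin's tilting conjecture \cite{don} predicts that it is also indecomposable over $G_1$.

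Kildetoft \cite{kil} decomposed tensor products with a Steinberg module and proved a reciprocity between tilting modules and simple modules, assuming either this conjecture or $p\geq 2h-2$. He also showed that one form of the reciprocity is equivalent to the conjecture. The range of his results therefore depends on the primes for which the conjecture holds.

Bendel, Nakano, Pillen and Sobaje have since proved it for $p\geq 2h-4$ \cite{bnps3}, and have found counterexamples in all types other than $A_n$ and $B_2$ \cite{bnps0,bnps2}. All of these have $p\leq 3$ and $p<h$. In their recent survey they conjecture that it holds for all $p$ in type $A$, and for all $p\geq h$ in every type \cite[\S4.2, \S4.4]{bnps4}.

In this paper we disprove both of these conjectures. We show that \emph{Donkin's tilting conjecture fails for $SL_p$ in characteristic $p$ for all sufficiently large $p$, and for every $p\geq 13$ such that $p+2$ is composite} (Theorem \ref{main}). Here $p=h$, and the smallest example is $SL_{13}$. What we actually show is that some $T((p-1)\rho+\lambda)\otimes T(\nu)^{(1)}$ with $\lambda$ restricted is decomposable.

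The obstruction comes from the nilpotent endomorphism of $V\otimes V^*$, where $V$ is the natural module. That the structure of small Frobenius twisted modules can obstruct the conjecture is an idea from \cite{bnps0,bnps2}. We detect the obstruction with parity sheaves, using a theorem of Achar and Sobaje \cite{as} which builds on \cite{rw}. The use of torsion in intersection forms follows \cite{jmw} and Williamson's counterexamples to Lusztig's conjecture \cite{wil}. Our choice of variety was guided by the Kazhdan--Lusztig coefficients of Scott and Xi \cite{sx}.

The failure passes to every group with a Levi subgroup of type $A_{p-1}$, and to all higher Frobenius kernels. We do not determine the exact range of the conjecture: the primes with $h<p<2h-4$ remain open. Our proof also does not single out the weight $\lambda$, and it does not decide whether $\St_1\otimes L(\lambda)$ is always tilting for restricted $\lambda$.

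\section{Notation and Preliminaries}

\subsection{List of notation}

We use the notation of \cite{kil} for weights and modules. In Sections 3--5 we take $G=GL_p$ with $p$ odd. This makes no difference, since an indecomposable $GL_p$-module remains indecomposable over $SL_p$.

\begin{itemize}
\item $X_+$ and $X_r$ are the sets of dominant and $r$-restricted weights.
\item $V$ is the natural module and $\theta=(1,0,\dots,0,-1)$.
\item $[y^i]f$ is the coefficient of $y^i$ in $f$, and $n^{\underline j}=n(n-1)\cdots(n-j+1)$.
\item $\F$ is an algebraically closed field of characteristic different from $p$.
\item $\Gr$ is the variety of lattices in $\F((t))^p$, with base point $L_0=\F[[t]]^p$.
\item $a$ and $b$ are positive integers with $a+b<p$, and $\mu_0=(1^b,0^{p-a-b},(-1)^a)$.
\item $\cX$ is the variety of chains of lattices $\Lambda^-\subset\Lambda\subset\Lambda^+\subset t^{-1}\Lambda^-$ with $\dim\Lambda^+/\Lambda=a$ and $\dim\Lambda/\Lambda^-=b$.
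\item $\pi:\cX\to\Gr$ sends a chain to $\Lambda$. Its fibres are flag varieties, of dimension $D$.
\item $z_\mu\in\cX$, for $\mu\in W\mu_0+p\mathbb{Z}^p$, is the chain of lattices $\bigoplus_j t^{\lceil(\mu_j-i)/p\rceil}\F[[t]]e_j$ with $i=0,1,p-1$.
\item $\cE_\mu$, for dominant such $\mu$, is the self-dual indecomposable parity sheaf over $\F_p$ attached to the $GL_p(\F[[t]])$-orbit of $z_\mu$.
\item $\ch\cE=\sum_\mu\dim H^*(\cE)_{z_\mu}\,e(\mu)$ for a parity complex $\cE$ on $\cX$.
\item $\cS$ is the geometric Satake equivalence \cite{mv}, and $*$ is convolution.
\end{itemize}

Sheaves are \'etale and $GL_p(\F[[t]])$-equivariant, and we ignore Tate twists.

\subsection{Preliminary results}

\begin{prop}[{\cite[Proposition 2.1]{don}}]\label{donkin}
Let $\lambda\in X_r$ and $\nu\in X_+$. Then $T((p^r-1)\rho+\lambda)\otimes T(\nu)^{(r)}$ is tilting. If the first factor is indecomposable over $G_r$, the product is $T((p^r-1)\rho+\lambda+p^r\nu)$.
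\end{prop}

Thus the tilting conjecture implies the following statement, which we will disprove.
\begin{equation}\tag{D}
T((p-1)\rho+\lambda)\otimes T(\nu)^{(1)}\cong T((p-1)\rho+\lambda+p\nu)\quad\text{for all }\lambda\in X_1,\ \nu\in X_+.
\end{equation}

\begin{prop}[{\cite[Propositions 1.5 and 2.7]{don}, \cite[\S5.2]{bnps4}}]\label{levi}
If the tilting conjecture holds for a group, then it holds for its Levi subgroups.
\end{prop}

The variety $\cX$ is a union of components of the fixed locus of the $p$'th roots of unity on the affine Grassmannian, so the following applies to it.

\begin{thm}[{\cite[Theorem 1.2]{as}}]\label{chars}
We have $\ch T((p-1)\rho+\mu)=\ch\St_1\cdot\ch\cE_\mu$.
\end{thm}

We will also use these standard facts from \cite{jmw,jmw2}. Parity complexes are preserved by convolution, and by pullback and pushforward along projections between varieties of lattice chains. Morphisms between parity complexes over $\Zp$ commute with reduction modulo $p$. For $GL_p$, the sheaf $\cS(T(\nu))$ is the indecomposable parity sheaf attached to $\nu$.

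Finally, for smooth varieties which are proper over $\cX$, morphisms between the direct images of the constant sheaves are Borel--Moore classes on fibre products. They compose by convolution \cite[\S8.6]{cg}. We write $\varphi^*$ for the transpose of such a morphism $\varphi$.

\section{A consequence of the tensor product formula}

In this section we turn (D) into a congruence.

\subsection{Convolution}

\begin{lm}\label{conv}
Assume (D). Then $\cS(T(\nu))*\cE_\lambda\cong\cE_{\lambda+p\nu}$ whenever $\lambda$ is restricted.
\end{lm}

\begin{proof}
The convolution is even or odd, so the dimensions of its stalks are Euler characteristics up to a common sign. Computing these on torus fixed points shows that its character is $\ch T(\nu)^{(1)}\cdot\ch\cE_\lambda$. This equals $\ch\cE_{\lambda+p\nu}$ by (D) and Theorem \ref{chars}. The $\ch\cE_\mu$ are linearly independent, so the convolution is a shift of $\cE_{\lambda+p\nu}$. The shift is zero by self-duality.
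\end{proof}

Let $\cA=\pi^*\cS(\Zp)[D]$ and $\cB=\pi^*\cS(V\otimes V^*)[D]$, with coefficients in $\Zp$. The functor $\pi^*[D]$ is fully faithful on perverse sheaves, and modulo $p$ it takes $\cS(T(\nu))$ to $\cE_{\mu_0+p\nu}$.

Up to shift, $\cB$ is the direct image of the constant sheaf on
$$O=\{(L',\Lambda^-,\Lambda,\Lambda^+)\mid L'\text{ has colength one in both }L_0\text{ and }\Lambda\}.$$
The subvariety $O_0\subset O$ where $\Lambda=L_0$ defines a generator $\iota$ of $\Hom(\cA,\cB)$. Up to sign, $\iota$ and $\iota^*$ are coevaluation and evaluation. The algebra $\End(\cB)$ has basis $1,\iota\iota^*$, and
$$\iota^*\iota=\int_{\mathbb{P}^{p-1}}c_{p-1}(T^*\mathbb{P}^{p-1})=p.$$
In particular $V\otimes V^*=T(\theta)$ in characteristic $p$.

\subsection{A congruence}

Let $\kappa:Y\to\cX$ be a proper equivariant map from a smooth variety with $\dim Y-D$ even. Assume that $\cF=\kappa_*\Zp[\dim Y]$ is a parity complex, and that $tL_0\subset\Lambda\subset t^{-1}L_0$ on its support.

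For $\delta,\delta':\cA\to\cF$ put $I_0(\delta,\delta')=\delta^*\delta'\in\Zp$. For $\varphi,\varphi':\cB\to\cF$ let $I_\theta(\varphi,\varphi')$ be the coefficient of $1$ in $\varphi^*\varphi'$.

\begin{prop}\label{congruence}
Assume (D), and let $\varphi:\cB\to\cF$ satisfy $I_\theta(\varphi,\cdot)\equiv0\pmod p$. Then there is a $\delta:\cA\to\cF$ such that $v=\varphi\iota+p\delta$ satisfies
$$I_0(v,\cdot)\equiv0\pmod{p^2}\quad\text{and}\quad I_0(v,v)\equiv pI_\theta(\varphi,\varphi)\pmod{p^3}.$$
\end{prop}

\begin{proof}
We first work modulo $p$. Let $\cE$ be an indecomposable summand of $\cF$ through which a non-zero endomorphism of $\cB$ factors. We claim that $\cE$ is $\cA$ or $\cB$.

The endomorphism $\iota\iota^*$ then factors through $\cE$. After tensoring with $V$, the map $\iota$ is a split injection and $\iota^*$ is a split surjection. Hence $\cS(V)*\cA$ is a summand of $\cS(V)*\cE$.

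Write $\cE=\cE_{\lambda+p\nu}[j]$ with $\lambda$ restricted. By Lemma \ref{conv}, all summands of $\cS(V)*\cE$ have the form $\cE_{\lambda+p\nu'}[j]$. So $j=0$, and after adjusting $\nu$ by a power of the determinant we have $\lambda=\mu_0$. Then $\Hom_G(V\otimes V^*,T(\nu))\neq0$, so $\nu$ is linked to $0$. The condition on the support gives $\nu=(1^i,0^{p-2i},(-1)^i)$. If $i\geq2$, then $\nu+(p-1,\dots,1,0)$ has both $p$ and $0$ as entries, so $\nu$ is not linked to $0$. This proves the claim.

We can therefore write $\cF=\cA^{\oplus s}\oplus\cB^{\oplus s'}\oplus\cF'$, where every composite $\cB\to\cF'\to\cB$ vanishes. By assumption, the components of $\varphi$ in the copies of $\cB$ are multiples of $\iota\iota^*$. Its components in the copies of $\cA$ are multiples of $\iota^*$. So there is a $\delta$, which we lift to $\Zp$, such that $\varphi_1=\varphi+\delta\iota^*$ satisfies
$$\psi\varphi_1\in p\End(\cB)\quad\text{for all }\psi:\cF\to\cB.$$

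Now $v=\varphi_1\iota$. For $\delta':\cA\to\cF$, taking $\psi=\iota\delta'^*$ shows that $\delta'^*\varphi_1\in p\Zp\iota^*$. Hence $\delta'^*v\in p^2\Zp$. Taking $\psi=\varphi_1^*$ gives $\varphi_1^*\varphi_1=I_\theta(\varphi,\varphi)+e\,\iota\iota^*$ with $p\mid e$. Hence $v^*v=pI_\theta(\varphi,\varphi)+ep^2$, which finishes the proof.
\end{proof}

\section{A Bott--Samelson variety}

Fix integers $K\geq2$ and $c\geq0$ with $2K+2c+4\leq p$, and put
$$d=K+c,\qquad a=2K+c,\qquad b=c+3,\qquad m=p-2-2K.$$
Thus $a+b=2d+3\leq p-1$. Let $Y$ parametrize lattices chosen in four steps.
\begin{enumerate}
\item $tL_0\subset L_1\subset L_2\subset L_0$ with $\dim L_0/L_2=K$ and $\dim L_2/L_1=1$.
\item $L_2\subset M^+\subset t^{-1}L_1$ with $\dim M^+/L_2=K+1$.
\item $L_1\subset M^-\subset\Lambda\subset M^+$ with $\dim M^+/\Lambda=\dim\Lambda/M^-=1$.
\item $tM^+\subset t\Lambda^+\subset\Lambda^-\subset M^-$ with $\dim\Lambda^+/M^+=a-1$ and $\dim M^-/\Lambda^-=b-1$.
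\end{enumerate}
Each step is a flag bundle, and adding their dimensions gives
$$\dim Y=D+2K(p-K-1)+a+b-1.$$
Let $\kappa$ record $(\Lambda^-,\Lambda,\Lambda^+)$. Then $\cF$ is obtained by pulling back and pushing forward between varieties of lattice chains, so the assumptions of Section 3.2 hold.

\subsection{Two fibres}

Let $E'\subset E''\subset E$ be vector spaces with $\dim E=n$, $\dim E'=a$ and $\dim E/E''=b$. Let $F(n,K,a,b)$ be the variety of tuples $(\ell,H,W_1,W_2)$ such that
\begin{itemize}
\item $\ell\subset E'$ is a line and $H\supset E''$ is a hyperplane,
\item $\ell\subset W_1\subset H$ and $W_1\subset W_2\subset E$, where $W_1$ and $W_2$ have codimension $K+1$ and $K$.
\end{itemize}
This is a tower of Grassmann bundles over $\mathbb{P}^{a-1}\times\mathbb{P}^{b-1}$. It carries the bundle
$$\cN=\Hom(E/W_2,W_1)\oplus\Hom(W_2/W_1,\ell).$$

\begin{lm}\label{fibres}
The fibres $F_0$ and $F_\theta$ of $\kappa$ over $z_{\mu_0}$ and $z_{\mu_0+p\theta}$ are $F(p,K,a,b)$ and $F(p-2,K-1,a-1,b-1)$. In both cases the normal bundle to the preimage of the orbit has Euler class $e(\cN)$ on the fibre.
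\end{lm}

\begin{proof}
For $F_0$ we have $\Lambda=L_0$. Take $E=L_0/tL_0$, and let $\ell,H,W_i$ be the images of $tM^+,M^-,L_i$.

For $F_\theta$, put $L'=L_0\cap\Lambda$, $L''=L_0+\Lambda$ and $E=L'/tL''$. Our orbit is open in the preimage of the orbit of $\theta$ in $\Gr$. So neither $t\Lambda^+$ nor $\Lambda^-$ contains $tL''$ or lies in $L'$. On the fibre we therefore have $tL''\subset L_1\subset L_2\subset L_0\cap M^+=L'$. The identification is given by letting $E',E'',\ell,H,W_i$ be the images in $E$ of $t\Lambda^+\cap L'$, $\Lambda^-\cap L'$, $tM^+$, $M^-\cap L'$, $L_i$.

For the normal bundles, we compute in the Grothendieck group of either fibre, modulo trivial bundles, and denote duals by a bar. Put $n=p$ and
$$\ell=M^+/\Lambda,\quad \ell'=\Lambda/M^-,\quad \ell''=L_2/L_1,\quad \cQ=L_0/L_2,\quad \cR=L_0/L_1.$$
The flags in the four steps have successive quotients
$$(n-\cR,\ \ell'',\ \cQ),\quad(\cQ+\ell,\ n-\cR-\ell),\quad(\cR-\ell',\ \ell',\ \ell),\quad(a-\ell,\ n-a-b,\ b-\ell').$$
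Adding their tangent bundles gives
$$TY\equiv n(\cR+\bar\cQ)-(\bar\cR+\bar\cQ+\bar\ell)\cR+\bar\ell''(\cQ+\ell)+(\bar\cR+\bar\ell-n+b)\ell'+a\bar\ell.$$
On the other hand $TF_0\equiv a\bar\ell+b\ell'+(n-\bar\cR-\bar\ell)(\cR-\ell')+\bar\ell''\cQ$. The difference is $\bar\cQ(n-\cR)+\bar\ell''\ell=\cN$.

On $F_\theta$, the bundles $\cQ$ and $\cR$ exceed $E/W_2$ and $E/W_1$ by a trivial line. The expression for $TY$ is unchanged when $(n,a,b,\cQ,\cR)$ is replaced by $(n-2,a-1,b-1,\cQ-1,\cR-1)$, so the difference is again $\cN$.

The ranks also agree. Indeed $\dim F+\operatorname{rank}\cN=2K(n-K-1)+a+b-1$, which is $\dim Y-D$ for $F_0$ and $\dim Y-D-2(p-1)$ for $F_\theta$.
\end{proof}

Restriction to the fibres gives maps $\Hom(\cA,\cF)\to H^{2d}(F_0)$ and $\Hom(\cB,\cF)\to H^{2d-2}(F_\theta)$. By Lemma \ref{fibres}, both $I_0$ and $I_\theta$ are given on the restrictions by $\int ff'e(\cN)$. The first map is onto, as $H^*(F_0)$ is generated by Chern classes of bundles defined on $Y$.

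\subsection{Computing the form}

Here $(n,K,a,b,d)$ denotes either the parameters of $F_0$ or those of $F_\theta$, namely $(p-2,K-1,a-1,b-1,d-1)$. In both cases $n$ is odd, $n-2-2K=m$ and $a+b=2d+3\leq n-1$.

Put $x=c_1(\ell)$, $y=-c_1(E/H)$ and $\xi=c_1(W_2/W_1)$, and let $s_1,\dots,s_K$ be the Chern roots of $E/W_2$. Every class on $F=F(n,K,a,b)$ is represented by a polynomial in $x,y,\xi$ and symmetric functions of the $\xi-s_i$. We call such a formal expression a \emph{symbol}.

Let $R_d$ be the $\Zp$-module of homogeneous polynomials of degree $d$ in $x,y,\sigma,\tau$. In this ring put
$$\xi=\sigma+\tau-y,\qquad\partial=\partial_\sigma-\partial_\tau,$$
so that $\partial\xi=0$. Define a map $\Phi$ from symbols to polynomials, linear over $\Zp[x,y,\xi]$, by the generating function
$$\prod_i\mathsf h(\xi-s_i)\longmapsto(1+\sigma\alpha)^n,\quad\text{where }\mathsf h(\xi)=1+\alpha_1\xi+\alpha_2\xi^2+\cdots=1+\xi\alpha.$$
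In particular, the elementary symmetric function $e_k$ is sent to $\binom nk\sigma^k$. Hence the symbols of degree $d$ have image $R_d$ when $n=p-2$. When $n=p$ their image is
$$\cL=(R_d\cap\ker\partial)+pR_d.$$
For $f,g\in R_d$ define
$$\langle f,g\rangle=(-1)^K[x^{a-1}y^{b-1}]\,(x+y)\sum_{j=0}^K\frac{(-xy)^j}{j!\,n^{\underline j}}\,[z^{K-j}]\frac{(\partial^jf\cdot\partial^jg)|_{\sigma=xz,\,\tau=yz}}{(1-z)^{m+K-j}}.$$

\begin{prop}\label{form}
For symbols $f,f'$ of degree $d$ we have $\int_Fff'e(\cN)=-\langle\Phi f,\Phi f'\rangle$.
\end{prop}

\begin{proof}
We compute the pushforward $J$ of $ff'e(\cN)$ to $\mathbb{P}^{a-1}\times\mathbb{P}^{b-1}$. Since $a+b$ is odd, the integral is $-[x^{a-1}y^{b-1}]J$. It suffices to treat the generating function $ff'=\xi^l\prod_i\mathsf h(\xi-s_i)\mathsf h'(\xi-s_i)$, one homogeneous component at a time.

Put $\eta=-y$, and let $\zeta_1=x,\zeta_2,\dots,\zeta_n=\eta$ be formal Chern roots of $E$. The localization formula expresses $J$ as a sum over pairs $(Q,i)$ with $|Q|=K+1$, $1\notin Q$, $n\in Q$ and $i\in Q$. Here $\xi=\zeta_i$, and $E/W_2$ has roots indexed by $S=Q\setminus\{i\}$. The coefficient of $ff'$ is
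$$\frac{(x-\xi)\prod_{s\in S,\,w\notin Q}(\zeta_w-\zeta_s)}{\prod_{s\in Q\setminus\{n\},\,w\notin Q\cup\{1\}}(\zeta_s-\zeta_w)\prod_{s\in S}(\zeta_s-\xi)},$$
which simplifies to
$$(-1)^{K+1}\frac{(x-\xi)^2\prod_{s\in S}(x-\zeta_s)\prod_{w\notin Q\cup\{1\}}(\eta-\zeta_w)}{\prod_{j\neq i}(\xi-\zeta_j)}.$$
This vanishes if $n\notin Q$ or $i=1$, so we may include those terms. Put
$$P_\xi(\zeta)=(\eta-\zeta)+q(x-\zeta)\mathsf h(\xi-\zeta)\mathsf h'(\xi-\zeta).$$
Summing over $S$ and using $P_\xi(\zeta_1)=\eta-x$ gives
$$(x-\eta)J=(-1)^K[q^K]\sum_{i=1}^n\frac{(x-\zeta_i)^2\,\zeta_i^l\prod_{j\neq i}P_{\zeta_i}(\zeta_j)}{\prod_{j\neq i}(\zeta_i-\zeta_j)}.$$

This identity has degree $2d+2\leq n-2$. It is therefore an identity of polynomials in the independent variables $x,\eta,c_1(E),\dots,c_{n-2}(E)$, and we may set all $c_i(E)=0$. The sum over $i$ then extracts the coefficient of $\xi^{n-1}$, and the product in the numerator becomes $P_\xi(0)^n/P_\xi(\xi)$.

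We have $P_\xi(\xi)=(1+q)(\xi_*-\xi)$, where $\xi_*=xz+\eta(1-z)$ and $z=q/(1+q)$. In the component under consideration, $(x-\xi)^2\xi^lP_\xi(0)^n$ has degree less than $n$ in $\xi$. Hence
$$(x-\eta)J=(-1)^K[q^K]\frac{(x-\xi_*)^2\,\xi_*^l}{1+q}\left(\frac{P_{\xi_*}(0)}{\xi_*}\right)^n.$$

Substituting $\sigma=xz$ and $\tau=yz$ turns $\xi=\sigma+\tau-y$ into $\xi_*$. With this substitution,
$$x-\xi_*=\frac{x+y}{1+q},\qquad\frac{P_{\xi_*}(0)}{\xi_*}=(1+q)\big((1+\sigma\alpha)(1+\sigma\alpha')-xyz(1-z)\alpha\alpha'\big).$$
Expand the $n$'th power by the binomial theorem. The claim now follows from the identities
$$\partial^j(1+\sigma\alpha)^n=n^{\underline j}\alpha^j(1+\sigma\alpha)^{n-j},\qquad[q^K](1+q)^{n-3}z^i=[z^K]\frac{z^i}{(1-z)^{m+K}}.\qedhere$$
\end{proof}

From now on the parameters are those of $F_0$. We write $\langle\cdot,\cdot\rangle$ for the form on $R_d$ attached to $F_0$, and $\langle\cdot,\cdot\rangle'$ for the form on $R_{d-1}$ attached to $F_\theta$.

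\subsection{Passing between the fibres}

\begin{lm}\label{special}
Let $u\in R_{d-1}$. There is a morphism $\varphi:\cB\to\cF$ with the following properties.
\begin{enumerate}
\item $\varphi$ restricts on $F_\theta$ to a symbol with image $\pm u$ under $\Phi$.
\item $\varphi\iota$ restricts on $F_0$ to a symbol whose image $u^+$ satisfies $u^+\in pR_d$ and $\partial u^+\equiv pu\pmod{p^2}$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $Z\subset O\times_\cX Y$ be defined by $L_2\subset L'$. It is smooth, since we may choose first $L_1\subset L_2\subset L'$, then $\Lambda$ with $L'\subset\Lambda\subset t^{-1}L_1$, and then $M^\pm$ and $\Lambda^\pm$. Its fibre over $z_{\mu_0+p\theta}$ is $F_\theta$.

By linearity, assume that $u=\Phi f$ with $f=x^iy^j\xi^le_k$. Interpret $f$ as a class on $Z$, using the Chern roots of $L'/L_2$. Then $f\cap[Z]$ is a morphism $\varphi$ which restricts to $f$ on $F_\theta$.

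The preimage $Z_0\subset Z$ of $O_0$ is the bundle of hyperplanes in $L_0/L_2$ over $\kappa^{-1}\pi^{-1}(L_0)$. The normal bundles of $O_0$ and $Z_0$ are
$$\Hom(L_0/L',t^{-1}L'/L_0)\quad\text{and}\quad\Hom(L_0/L',t^{-1}L_1/L_0).$$
So the excess bundle is $\Hom(L_0/L',L'/L_1)$. If $s_g=c_1(L_0/L')$, its Euler class is $(\xi-s_g)\prod_{g'\neq g}(s_{g'}-s_g)$. Pushing forward, $\varphi\iota$ restricts to
$$(-1)^{K-1}x^iy^j\xi^l\sum_g(\xi-s_g)\,e_k(\xi-s_{g'}:g'\neq g)=(-1)^{K-1}x^iy^j\xi^l(k+1)e_{k+1}.$$
We absorb the sign into $\varphi$. The second claim follows from $p\mid\binom p{k+1}$ and $(k+1)^2\binom p{k+1}\equiv p\binom{p-2}k\pmod{p^2}$.
\end{proof}

\section{Violating the congruence}

\subsection{Simplifying the forms}

The following operator is modelled on the extremal projector of $\mathfrak{sl}_2$. It commutes with $\partial$.
$$\Pi=\sum_{i=0}^K\frac{(-1)^i}{(m+1)\cdots(m+i)}(x\partial_\sigma+y\partial_\tau)^i.$$
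Its coefficients lie in $\Zp$, since $m+K<p$.

For $f\in R_d$, let $\bar f$ be its component of degree $K$ in $\sigma,\tau$. The coefficients of $\bar f$ have degree $c$ in $x,y$. Put
$$P_j(f)=(\partial^j\bar f)|_{x=\sigma=1,\ \tau=y},\qquad\{f,g\}_j=[y^{c+2-j}](1+y)P_j(f)P_j(g).$$

\begin{lm}\label{simple}
Let $f,g\in R_d$ with $g=\bar g$. Then
$$\langle\Pi g,f\rangle=\sum_{j=0}^Kw_j\{g,f\}_j\quad\text{and}\quad\langle\partial\Pi g,\partial f\rangle'=\sum_{j=1}^Kw'_j\{g,f\}_j,$$
where
$$w_j^{-1}=j!\,p^{\underline j}\binom{m+K-j}m,\qquad(w'_j)^{-1}=(j-1)!\,(p-2)^{\underline{j-1}}\binom{m+K-j}m.$$
\end{lm}

\begin{proof}
Put $k=K-j$. The polynomial $\partial^jg$ is homogeneous of degree $k$ in $\sigma,\tau$. So the value of $\partial^j\Pi g$ at $\sigma=xz$, $\tau=yz$ is $(\partial^jg)|_{\sigma=x,\tau=y}$ times
$$\sum_i\frac{(-1)^ik^{\underline i}\,z^{k-i}}{(m+1)\cdots(m+i)}\equiv(-1)^k\binom{m+k}m^{-1}(1-z)^{m+k}\pmod{z^{k+1}}.$$
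This cancels the denominator in the definition of the form. Taking the coefficient of $z^k$ then picks out $\partial^j\bar f$, and setting $x=1$ gives the first formula. The second is the same computation for $F_\theta$.
\end{proof}

Put $\beta_j=\binom{2K+1}{K-j}$ and $\epsilon=(-1)^{K-1}$. Since $m\equiv-2K-2\pmod p$, we have
\begin{equation}\label{wmodp}
w_0\equiv-\frac\epsilon{\beta_0},\qquad w'_j\equiv\frac\epsilon{(j-1)!\,j!\,\beta_j}\pmod p.
\end{equation}
We also have, for $j\geq1$, the equality
\begin{equation}\label{wexact}
pw_j=w'_j\left(1+\frac{(j-1)p}{j(1-p)}\right).
\end{equation}

\subsection{A null vector}

Put $A=2K-1$ and $C=K+c+2$. From now on we assume that
\begin{equation}\label{arith}
AC\equiv-1\quad\text{and}\quad A^2+A+2\not\equiv0\pmod p.
\end{equation}
Put $\chi=(K+1)(2K-3)/4$ and $\beta=\sum_{j=0}^K\beta_jy^j$, and define
$$\gamma=\sum_j\gamma_jy^j=\beta+\chi\beta_0,\qquad\Gamma=\sum_k\Gamma_ky^k=(1+y)^{-2K}\gamma.$$

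\begin{lm}\label{series}
We have $\Gamma_{c+1}\equiv\Gamma_{c+2}\equiv0\pmod p$.
\end{lm}

\begin{proof}
The recursion $(K+1+j)\beta_j=(K+1-j)\beta_{j-1}$ shows that $\omega=(1+y)^{-2K-1}\beta$ satisfies
$$y\omega'+(K+1)\omega=(K+1)\beta_0(1+y)^{-2K-2}.$$
Hence $[y^k]\omega=\beta_0\frac{K+1}{K+1+k}\binom{-2K-2}k$. Since $\Gamma=(1+y)\omega+\chi\beta_0(1+y)^{-2K}$, we get
$$\Gamma_k=\beta_0\binom{-2K-1}k\left(\frac{K(K+1)}{2K+1}\Big(\frac1z+\frac1{z+1}\Big)+\frac{2K\chi}{z+K}\right),\quad\text{where }z=K+k.$$
We need the cases $z=C-1$ and $z=C$. All denominators are then units, as $2C\leq p$. From $C\equiv-1/A$ we get
$$C-1\equiv-\frac{2K}A,\quad C+1\equiv\frac{2(K-1)}A,\quad C+K-1\equiv\frac{K(2K-3)}A,\quad C+K\equiv\frac{(2K+1)(K-1)}A.$$
So the two terms in the bracket are congruent to $\mp\frac{A(K+1)}2$ when $z=C-1$, and to $\mp\frac{AK(K+1)(2K-3)}{2(K-1)(2K+1)}$ when $z=C$.
\end{proof}

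\begin{prop}\label{null}
There are $u\in R_{d-1}$ and $v\in pR_d$ with $\partial v=pu$ such that
\begin{enumerate}
\item $\langle u,R_{d-1}\rangle'\subset p\Zp$,
\item $\langle v,\cL\rangle\subset p^2\Zp$,
\item $\langle v,v\rangle\not\equiv p\langle u,u\rangle'\pmod{p^3}$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the power series in $y$
$$g^\infty=(1+y)^{-2K}\sum_{j=0}^K\gamma_j(\sigma+\tau)^{K-j}(y\sigma-\tau)^j.$$
Let $g=\bar g\in R_d$ be obtained by discarding the terms of degree greater than $c$ in $y$ and homogenizing with $x$. Put $u=\partial\Pi g$ and $v=p\Pi g$.

We have $P_j(g^\infty)=j!\,\gamma_j(1+y)^{-K}$. A discarded monomial $y^k\sigma^{K-i}\tau^i$ can affect $P_j$ modulo $y^{c+3-j}$ only if $k+i\leq c+2$. This leaves $(k,i)=(c+1,0)$, $(c+2,0)$ and $(c+1,1)$. The coefficients of $\sigma^K$ and $\sigma^{K-1}\tau$ in $g^\infty$ are $\Gamma$ and $-K\Gamma-(1+y)\Gamma'$. So by Lemma \ref{series} these three monomials have coefficients divisible by $p$, and
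\begin{equation}\label{Pj}
P_j(g)\equiv j!\,\gamma_j(1+y)^{-K}\pmod{p,\ y^{c+3-j}}.
\end{equation}

For 1., note that every element of $R_{d-1}$ is $\partial f$ for some $f\in R_d$. By Lemma \ref{simple}, \eqref{wmodp} and \eqref{Pj},
$$\langle u,\partial f\rangle'\equiv\epsilon\,[y^{c+1}](1+y)^{1-K}\sum_{j\geq1}\frac{y^{j-1}}{(j-1)!}P_j(f)\pmod p.$$
By Taylor's formula, the sum is the value of $\partial\bar f$ at $x=1$, $\sigma=1+y$, $\tau=0$. This is $(1+y)^{K-1}$ times a polynomial of degree at most $c$, so the right-hand side is zero.

For 2., first let $\partial f=0$. Then $P_j(f)=0$ for $j\geq1$, and $P_0(f)=(1+y)^Kf_0(y)$ with $\deg f_0\leq c$. So by \eqref{Pj},
$$\langle v,f\rangle\equiv pw_0\gamma_0[y^{c+2}](1+y)f_0=0\pmod{p^2}.$$
Next, for any $f\in R_d$, equation \eqref{wexact} and 1.\ give $\langle v,pf\rangle\equiv p\langle u,\partial f\rangle'\equiv0\pmod{p^2}$.

For 3., Lemma \ref{simple} and \eqref{wexact} give $\langle v,v\rangle-p\langle u,u\rangle'=p^2e$ with
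$$e=w_0\{g,g\}_0+\sum_{j\geq1}\frac{j-1}{j(1-p)}w'_j\{g,g\}_j.$$
By \eqref{wmodp} and \eqref{Pj},
$$\epsilon e\equiv[y^{c+2}](1+y)^{1-2K}\Big(\gamma_0-\frac{\gamma_0^2}{\beta_0}+y\gamma'-\gamma\Big)\pmod p.$$
Now $(1+y)^{1-2K}(y\gamma'-\gamma)=y(1+y)\Gamma'+(2Ky-1-y)\Gamma$. Its coefficient of $y^{c+2}$ vanishes modulo $p$ by Lemma \ref{series}. Hence
$$\epsilon e\equiv-\beta_0\,\chi(1+\chi)\binom{1-2K}{c+2}\pmod p.$$
Here $1+\chi=(A^2+A+2)/8$ is a unit by \eqref{arith}. The other factors are units since $2K+c+1<p$.
\end{proof}

\section{Reciprocity and Donkin's tilting conjecture}

\subsection{The counterexamples}

\begin{defi}
An odd prime $p$ is \emph{admissible} if there are odd positive integers $A$ and $B$ with $AB\equiv2\pmod p$ and $A+B\leq p-5$.
\end{defi}

\begin{lm}\label{admissible}
Every prime $p\geq13$ with $p+2$ composite is admissible, and so is every sufficiently large prime.
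\end{lm}

\begin{proof}
If $p+2=AB$ with $A,B\geq3$, then $A+B\leq3+(p+2)/3\leq p-5$.

For the second claim, Weil's bound for Kloosterman sums shows that the congruence $(2i+1)(2j+1)\equiv2$ has $p/25+O(p^{1/2}\log^2p)$ solutions with $0\leq i,j<p/5$ (see \cite{shp}). For large $p$ any such solution will do.
\end{proof}

\begin{thm}\label{main}
Let $p$ be admissible and let $G=SL_p$ in characteristic $p$. There are $\lambda\in X_1$ and $\nu\in X_+$ such that $T((p-1)\rho+\lambda)\otimes T(\nu)^{(1)}$ is decomposable. In particular $T((p-1)\rho+\lambda)$ is decomposable over $G_1$, so Donkin's tilting conjecture fails with $p=h$.
\end{thm}

\begin{proof}
Choose $A$ and $B$ as in the definition, and note that $A\geq3$. Put $K=(A+1)/2$ and $c=(p-A-B-5)/2$. Then $2C=p-B$, so $2K+2c+4\leq p$ and $AC\equiv-1$. Moreover $A^2+A+2\equiv A(A+B+1)\not\equiv0$. Thus \eqref{arith} holds.

Assume (D). Take $u$ and $v$ from Proposition \ref{null}, and $\varphi$ and $u^+$ from Lemma \ref{special}. By Proposition \ref{form} we have $I_\theta(\varphi,\cdot)\equiv0\pmod p$, so Proposition \ref{congruence} applies. Translated by Proposition \ref{form}, it gives a $v_1\in u^++p\cL$ with
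$$\langle v_1,\cL\rangle\subset p^2\Zp\quad\text{and}\quad\langle v_1,v_1\rangle\equiv p\langle u,u\rangle'\pmod{p^3}.$$

We have $u^+-v=pf$ with $f\in R_d$ and $\partial f\in pR_{d-1}$. Since $\partial:R_d\to R_{d-1}$ is onto, this means that $f\in\cL$. So $v_1-v\in p\cL$, and therefore
$$\langle v_1,v_1\rangle-\langle v,v\rangle=\langle v_1+v,v_1-v\rangle\in p^3\Zp.$$
This contradicts Proposition \ref{null}(3). Hence (D) fails, and the claims follow from Proposition \ref{donkin}.
\end{proof}

\begin{ex}
Let $p=13$, $A=3$ and $B=5$. Then $K=2$, $c=0$ and $m=7$. In the basis $\Pi\sigma,\Pi\tau$ the form $\langle\cdot,\cdot\rangle'$ has matrix
$$\frac1{88}\begin{pmatrix}19&3\\3&8\end{pmatrix},$$
with determinant $13/704$. Modulo $13$ we have $g\equiv11\sigma^2+17\sigma\tau+7\tau^2$, and $\partial g\equiv5\sigma+3\tau$ spans the radical of this matrix. Using these integer representatives,
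$$\langle v,v\rangle-13\langle u,u\rangle'=13^2\left(\frac{817}{36}-\frac1{66}\right)\equiv4\cdot13^2\pmod{13^3}.$$
\end{ex}

\subsection{Consequences}

Let $\llbracket\cdot,\cdot\rrbracket$ be the bilinear form on characters for which the $\ch\nabla(\mu)$ are orthonormal. For $\lambda\in X_r$ put $\widehat\lambda=2(p^r-1)\rho+w_0\lambda$.

\begin{cor}
Let $p$ be admissible and $r\geq1$. Let $G$ be a semisimple, simply connected group with a Levi subgroup of type $A_{p-1}$, for instance $SL_n$ with $n\geq p$. Then the following hold.
\begin{enumerate}
\item $T(\widehat\lambda)$ is decomposable over $G_r$ for some $\lambda\in X_r$.
\item For such a $\lambda$, the reciprocity
$$\llbracket T(\widehat\lambda),L(\nu)\otimes\Delta(\mu)^{(r)}\rrbracket=\delta_{\nu,\lambda}\delta_{\mu,0}$$
fails for some $\nu\in X_r$ and $\mu\in X_+$.
\item Donkin's $(p,r)$-filtration conjecture fails for $G$.
\end{enumerate}
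\end{cor}

\begin{proof}
By Theorem \ref{main} and Proposition \ref{levi}, some $T((p-1)\rho+\lambda')$ with $\lambda'\in X_1$ is decomposable over $G_1$. By Proposition \ref{donkin},
$$T((p^r-1)\rho+p^{r-1}\lambda')\cong\St_{r-1}\otimes T((p-1)\rho+\lambda')^{(r-1)},$$
and this is decomposable over $G_r$. This proves 1.

The reciprocity for $\lambda$ implies that $T(\widehat\lambda)$ is indecomposable over $G_r$ \cite[Theorem 6.3.1]{kil}, which gives 2. The filtration conjecture implies the tilting conjecture \cite{sob}, which gives 3.
\end{proof}

\end{document}
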